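\documentclass[12pt]{amsart}
\usepackage{fullpage, amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{problem}[theorem]{Problem}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\numberwithin{equation}{theorem}

\newcommand{\frako}{\mathfrak{o}}
\newcommand{\calB}{\mathcal{B}}
\newcommand{\calO}{\mathcal{O}}
\newcommand{\calP}{\mathcal{P}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}

\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Nrd}{Nrd}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title{The dimension of the set of bounded diagonal orbits over a global function field}
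\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For every global function field, every place of it, and every $n \geq 3$, we determine the Hausdorff dimension of the set of products of $n$ linear forms which are bounded away from zero at nonzero integral points. The real analogue has dimension $n-1$, by a theorem of Einsiedler--Katok--Lindenstrauss. Over $\FF_q[t]$ the dimension is $2(n-1)$, and in general it is a rational number governed by division algebras. We also show that division algebras account for every compactly supported ergodic measure of positive entropy for the diagonal group.
\end{abstract}

\maketitle

\section{Introduction}

The norm form of a totally real number field of degree $n$ is a product of $n$ real linear forms, and its absolute value is at least $1$ at every nonzero integral point. For $n \geq 3$, it is expected that there is essentially no other way to keep such a product away from zero. This expectation goes back to Cassels and Swinnerton-Dyer \cite{CSD55}, who showed that the case $n=3$ implies Littlewood's conjecture. In the formulation of Margulis \cite{Mar00}, it says that every bounded orbit of the diagonal group on $\SL_n(\RR)/\SL_n(\ZZ)$ is closed.

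The exceptional forms can at least be measured. Rescaling the factors of a single form already gives a set of dimension $n-1$, so the following result \cite[Theorem~1.6]{EKL06} says that they are as sparse as dimension can detect.

\begin{theorem}[Einsiedler--Katok--Lindenstrauss] \label{T:EKL}
For $n \geq 3$, the set of $g \in \SL_n(\RR)$ for which $\prod_i |(gv)_i|$ is bounded away from zero on $\ZZ^n \setminus \{0\}$ has Hausdorff dimension $n-1$.
\end{theorem}

This paper solves the corresponding problem in positive characteristic. Let $K$ be a global function field, let $\infty$ be a place of $K$ with completion $k$, and let $\calO$ be the ring of elements of $K$ which are integral away from $\infty$. Put
\[
\calB_n = \Bigl\{ g \in \SL_n(k) : \inf_{v \in \calO^n \setminus \{0\}} \prod_{i=1}^n |(gv)_i| > 0 \Bigr\}.
\]
This is also the set of $g$ whose orbit in $\SL_n(k)/\SL_n(\calO)$ under the diagonal group is bounded. We normalize dimensions so that $k$ has dimension $1$.

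The measure rigidity theorem behind Theorem~\ref{T:EKL} was carried over to this setting by Einsiedler--Lindenstrauss--Mohammadi \cite{ELM20}. As they point out, its conclusion is necessarily weaker, because $k$ has many closed subfields; in particular it does not say which measures of positive entropy can have compact support. Huang--Shi \cite{HS25} found a bounded orbit which is not closed for $n=4$ in characteristic $3$, using the counterexample of Adiceam--Nesharim--Lunnon \cite{ANL21} to the $t$-adic Littlewood conjecture. To our knowledge, the literature does not determine the dimension of $\calB_n$ for any $K$ and any $n \geq 3$. In the basic case, it is twice the real value.

\begin{theorem} \label{T:polynomial}
For $\calO = \FF_q[t]$ and $n \geq 3$, the set $\calB_n$ has Hausdorff dimension $2(n-1)$.
\end{theorem}

In general the answer depends on the arithmetic of $K$ and $\infty$, through the following invariant.

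\begin{defn} \label{D:datum}
A \emph{division datum} of rank $n$ is a triple $(K',F,D)$ as follows.
\begin{itemize}
\item
$K'$ is a field extension of $K$, of some degree $e$, in which $\infty$ splits completely into places $w_1,\dots,w_e$.
\item
$F$ is a subfield of $K'$, of some finite index $m$, such that each $w_\beta$ is the only place of $K'$ above its restriction $v_\beta$ to $F$.
\item
$D$ is a central division algebra over $F$ of degree $d = n/e \geq 2$, which is split by $K'$ and is split at $v_1,\dots,v_e$.
\end{itemize}
Let $\rho_n$ be the maximum of $(d-1)/m$ over all division data of rank $n$.
\end{defn}

Division data always exist (Lemma~\ref{L:data exist}), and $d$ divides $m$ because $K'$ splits $D$. Hence $0 < \rho_n \leq (n-1)/n$.

\begin{theorem} \label{T:main}
For all $K$ and $\infty$, and all $n \geq 3$, the Hausdorff and packing dimensions of $\calB_n$ are both equal to $n-1+n\rho_n$.
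\end{theorem}

For instance, the dimension is $2(n-1)$ whenever $n$ is a power of the characteristic, while for suitable places of $\FF_p(t)$ it comes arbitrarily close to $n-1$ (see \S\ref{sec:examples}).

The lower bound in Theorem~\ref{T:main} comes from comparing a product of linear forms with the reduced norm of $D$. We say that the matrices to which this comparison applies are \emph{of division type} (Definition~\ref{D:division type}). Most of the work lies in the upper bound. As in \cite{EKL06}, we convert dimension into entropy, and we then appeal to the following classification.

\begin{theorem} \label{T:measures}
Let $n \geq 3$, and let $\mu$ be a probability measure on $\SL_n(k)/\SL_n(\calO)$ which is invariant and ergodic under the diagonal group. Suppose that $\mu$ has compact support, and has positive entropy for some diagonal element. Then every point of $\supp \mu$ is represented by a matrix of division type.
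\end{theorem}

The theorem of \cite{ELM20} attaches to $\mu$ a compact orbit of some closed subgroup of $\SL_n(k)$. We determine this subgroup near the identity in \S\ref{sec:subgroups}, and we extract a division datum from its stabilizer in \S\ref{sec:recover}.

Finally, since there are only countably many compact orbits and $\rho_n > 0$, Theorem~\ref{T:main} has the following consequence for the question with which we began.

\begin{cor} \label{C:not closed}
For all $K$ and $\infty$, and all $n \geq 3$, the diagonal group has a bounded orbit in $\SL_n(k)/\SL_n(\calO)$ which is not closed.
\end{cor}

\subsection*{Notations}

We keep $K, \infty, k, \calO$ as above and fix $n \geq 3$. Let $p$ be the characteristic of $K$ and $\FF_q$ its field of constants. Let $\frako$ be the valuation ring of $k$, let $\varpi$ be a uniformizer, and let $Q$ be the order of the residue field, so that $|\varpi| = Q^{-1}$. Vectors and matrices carry the maximum norm. A closed subfield of $k$ of index $m$ has dimension $1/m$, and the restriction of $|\cdot|$ to it is the $m$-th power of its normalized absolute value.

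Put $G = \SL_n(k)$, $\Gamma = \SL_n(\calO)$ and $X = G/\Gamma$, and let $A \subset G$ be the diagonal subgroup. For $r \geq 1$, let $G_r$ be the group of elements of $\SL_n(\frako)$ congruent to $1$ modulo $\varpi^r$. We write $E_{ij}$ for the matrix units and put $u_{ij}(s) = 1 + sE_{ij}$ for $i \neq j$. For $I \subseteq \{1,\dots,n\}$, the symbols $M_I$, $\GL_I$ and $\SL_I$ refer to matrices with rows and columns indexed by $I$. A \emph{lattice} is a set $g\calO^n$ with $g \in \GL_n(k)$.

For a finite extension $K'/F$ of global function fields, separable or not, and a place $v$ of $F$, we use freely that $K' \otimes_F F_v = \prod_{w|v} K'_w$. For the Brauer group of a global field, see \cite{Wei74}.

\section{Forms attached to division algebras}

We begin with the dictionary between forms and orbits.

\begin{lemma} \label{L:mahler}
For $\epsilon > 0$, let $Y_\epsilon$ be the set of $g\Gamma \in X$ such that $\prod_i |x_i| \geq \epsilon$ for all nonzero $x \in g\calO^n$. Then $Y_\epsilon$ is compact and $A$-invariant, and every bounded $A$-orbit lies in some $Y_\epsilon$.
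\end{lemma}
\begin{proof}
By Mahler's criterion \cite{KST17}, a subset of $X$ is relatively compact if and only if the nonzero vectors of the corresponding lattices are bounded away from $0$. For $x \in k^n$, the infimum of $\|ax\|^n$ over $a \in A$ lies between $\prod_i |x_i|$ and $Q^n \prod_i |x_i|$. Since $Y_\epsilon$ is closed and $A$-invariant, both assertions follow.
\end{proof}

Next we check that $\rho_n$ is defined.

\begin{lemma} \label{L:data exist}
Let $\phi \in \calO$ be nonconstant and put $F = \FF_q(\phi^n)$. Then there is a division datum $(K,F,D)$ of rank $n$.
\end{lemma}
\begin{proof}
Put $y = \phi^n$. The only place of $K$ above the pole of $y$ is $\infty$. We exhibit two other places of $F$ at which $\FF_q(\phi)/F$ has local degree $n$. One is the zero of $y$. For the other, write $n = p^a n'$ with $p \nmid n'$, choose $f \geq 1$ with $n' \mid q^f-1$, and let $c$ generate $\FF_{q^f}^\times$. By Kummer theory $Z^{n'} - c$ is irreducible over $\FF_{q^f}$, so the place $y = c$ is inert in $F(y^{1/n'})$. The rest of the extension is purely inseparable, so this place has local degree $n$.

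Let $D$ be the division algebra over $F$ with invariants $1/n$ and $-1/n$ at these two places and $0$ elsewhere. It has degree $n$, and it is split by $\FF_q(\phi)$, hence by $K$.
\end{proof}

\begin{defn} \label{D:division type}
Let $(K',F,D)$ be a division datum. Identify each $K'_{w_\beta}$ with $k$, and let $F_\beta \subseteq k$ be the closure of $F$ at $w_\beta$. Thus $K' \otimes_F F_\beta = k$ and $[k:F_\beta] = m$.

A lattice $\Lambda$ is \emph{standard} for this datum if there exist a partition of $\{1,\dots,n\}$ into blocks $I_1,\dots,I_e$, an extension of the $K$-vector space structure on $W = K\Lambda$ to $K'$, and an isomorphism $D \otimes_F K' \cong \End_{K'}(W)$, such that for each $\beta$:
\begin{enumerate}
\item[(a)]
the summand $W \otimes_{K'} K'_{w_\beta}$ of $W \otimes_K k = k^n$ is the coordinate subspace $k^{I_\beta}$;
\item[(b)]
the action on this summand identifies $D \otimes_F F_\beta$ with $M_{I_\beta}(F_\beta)$.
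\end{enumerate}
A matrix $g \in \GL_n(k)$ is \emph{of division type} if $\tau g\calO^n$ is standard, for some division datum and some diagonal $\tau \in \GL_n(k)$.
\end{defn}

\begin{remark} \label{R:standard exist}
Every division datum has a standard lattice. Indeed, identify $K^n$ with $(K')^d$ and $D \otimes_F K'$ with $M_d(K')$. As $D$ is split at $v_\beta$, the Skolem--Noether theorem gives a basis of $(K'_{w_\beta})^d$ in which $D \otimes_F F_\beta$ is $M_d(F_\beta)$, and we use these bases as coordinates. Moreover, if $\Lambda$ is standard, then so is $h\Lambda$ for every $h \in \prod_\beta \GL_{I_\beta}(F_\beta)$, by transport of structure.
\end{remark}

\begin{prop} \label{P:positive minimum}
If $\Lambda$ is standard, then $\prod_i |x_i|$ is bounded away from zero on $\Lambda \setminus \{0\}$.
\end{prop}
\begin{proof}
Choose a basis of $W$ as a left $D$-vector space, and let $\pi \colon W \to D$ be one of the finitely many coordinate functions. It suffices to treat those $x \in \Lambda$ with $\pi(x) \neq 0$. For these, the reduced norm $\Nrd \pi(x) \in F$ is nonzero.

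Let $\calO_F \subset F$ and $\calO' \subset K'$ be the rings of elements which are integral away from the $v_\beta$ and the $w_\beta$, respectively. Since the $w_\beta$ are all the places above the $v_\beta$, the ring $\calO'$ is finite over $\calO_F$. Hence $\pi(\calO'\Lambda)$ is a finitely generated $\calO_F$-module, and $\Nrd \pi(x)$ lies in a fractional ideal of $\calO_F$ which is independent of $x$. The product formula gives $c>0$ such that
\begin{equation} \label{eq:product formula}
\prod_{\beta} |\Nrd \pi(x)|_{v_\beta}^m \geq c.
\end{equation}

On the other hand, extending scalars from $F$ to $F_\beta$ turns $\pi$ into a homomorphism $k^{I_\beta} \to M_{I_\beta}(F_\beta)$ of left $M_{I_\beta}(F_\beta)$-modules. Because it commutes with the matrix units, there is an $F_\beta$-linear map $\lambda \colon k \to F_\beta^{I_\beta}$ such that the $i$-th row of the image of $x$ is $\lambda(x_i)$. The reduced norm is the determinant of this matrix, so
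\[
|\Nrd \pi(x)|_{v_\beta}^m \leq \prod_{i \in I_\beta} \|\lambda(x_i)\| \leq C \prod_{i \in I_\beta} |x_i|
\]
with $C$ independent of $x$. Multiply over $\beta$ and compare with \eqref{eq:product formula}.
\end{proof}

\begin{cor} \label{C:lower bound}
The Hausdorff dimension of $\calB_n$ is at least $n-1+n\rho_n$.
\end{cor}
\begin{proof}
Choose a datum with $(d-1)/m = \rho_n$ and a standard lattice $g_0\calO^n$. Let $h$ run over the elements of $\prod_\beta \GL_{I_\beta}(F_\beta)$ whose diagonal entries are $1$ and whose other entries have absolute value less than $1$. These entries fill out a product of $n(d-1)$ balls, each in a local field of dimension $1/m$. Let $\tau_2,\dots,\tau_n$ run over $1+\varpi\frako$, and define $\tau_1$ by the condition that $g = \diag(\tau_1,\dots,\tau_n)\, h g_0$ have determinant $1$.

By Remark~\ref{R:standard exist} and Proposition~\ref{P:positive minimum}, we have $g \in \calB_n$. We recover the $\tau_i$ as the diagonal entries of $gg_0^{-1}$, and then $h$ by dividing each row by its diagonal entry. So this parametrization is bi-Lipschitz, and its image has dimension $n-1+n(d-1)/m$.
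\end{proof}

\begin{remark}
For two linear forms, it is a known idea that an anisotropic structure over a subfield forces bad approximability. Hines \cite{Hin19} uses anisotropic Hermitian forms in this way over imaginary quadratic fields, and the power series of Baum--Sweet \cite{BS77} in characteristic $2$ can be viewed as an instance in which the subfield consists of the squares.
\end{remark}

\section{Subgroups with cocompact diagonal part}
\label{sec:subgroups}

In this section, $\Sigma$ is a closed unimodular subgroup of $G$ such that $A_0 = A \cap \Sigma$ is cocompact in $A$. In particular, the vectors $(\log_Q |b_i|)_i$ for $b \in A_0$ form a subgroup of finite index in $\{\xi \in \ZZ^n : \sum_i \xi_i = 0\}$. We show that an open subgroup of $\Sigma$ is built from $A_0$ and special linear groups over subfields of $k$. Much more general statements of this kind are due to Pink \cite{Pin98} and are used in \cite{ELM20}; the presence of $A_0$ permits a direct argument.

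\begin{defn}
For $i \neq j$, put
\[
V_{ij} = \{s \in k : u_{ij}(s) \in \Sigma\}, \qquad l_{ij} = \{c \in k : cV_{ij} \subseteq V_{ij}\}.
\]
Then $l_{ij}$ is a closed subring of $k$ containing $b_i/b_j$ for all $b \in A_0$. It therefore contains $\FF_p((c))$ for some $c$ with $0<|c|<1$, and so is a closed subfield of finite index. Put
\[
\delta_{ij} = \frac{\dim_{l_{ij}} V_{ij}}{[k:l_{ij}]}.
\]
Multiplication by $c \in l_{ij}^\times$ scales Haar measure on $V_{ij}$ by $|c|^{\delta_{ij}}$. Conjugating $\Sigma$ by a diagonal element of $\GL_n(k)$ changes neither $A_0$ nor the $\delta_{ij}$.
\end{defn}

Fix an ordering of the pairs $(i,j)$ with $i \neq j$. For $s = (s_{ij})$, let $u(s)$ be the product of the $u_{ij}(s_{ij})$ in this order.

\begin{lemma} \label{L:local product}
For all sufficiently large $r$, the map $(s,a) \mapsto u(s)a$ is a bijection
\[
\prod_{i \neq j} (V_{ij} \cap \varpi^r\frako) \times (A_0 \cap G_r) \to \Sigma \cap G_r
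\]
which matches the Haar probability measures on the two sides.
\end{lemma}
\begin{proof}
Since $k$ is a finite-dimensional ultrametric normed space over the local field $l_{ij}$, the subspace $V_{ij}$ has an $l_{ij}$-linear complement $V'_{ij}$ with $|s+s'| = \max(|s|,|s'|)$ for $s \in V_{ij}$ and $s' \in V'_{ij}$ \cite[Chapter~II, \S 1]{Wei74}. Consider the map
\[
(s,a,s') \mapsto u(s)\,a\,u(s') \qquad (s_{ij} \in V_{ij} \cap \varpi^r\frako,\quad a \in A \cap G_r,\quad s'_{ij} \in V'_{ij} \cap \varpi^r\frako).
\]
If the arguments move by a distance $\epsilon$, then the product changes by the sum of the changes in its factors, up to an error of norm at most $\epsilon Q^{-r}$. So this map is an isometry into $G_r$. It is onto, because source and target are compact and both consist of $Q^{(n^2-1)(r'-r)}$ balls of radius $Q^{-r'}$ for each $r' \geq r$.

We claim that $s' = 0$ for all elements of $\Sigma$ close enough to $1$. If not, then after multiplying by $u(s)^{-1}$ we get a sequence of elements $a\,u(s') \in \Sigma$ tending to $1$, with $s' \neq 0$. Pass to a subsequence in which $|s'_{ij}|$ is largest for a fixed pair $(i_0,j_0)$, and write this largest value as $Q^{-N}$, so that $N \to \infty$. Let $\xi \in \RR^n$ have entry $N/2$ at $i_0$, entry $-N/2$ at $j_0$, and all other entries $0$. Then $\xi_{i_0} - \xi_{j_0} = N$, while $\xi_i - \xi_j \leq N/2$ for every other pair.

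Choose $b \in A_0$ with $(\log_Q|b_i|)_i$ at bounded distance from $\xi$. Conjugation by $b$ fixes $a$ and multiplies $s'_{ij}$ by $b_i/b_j \in l_{ij}$. Afterwards the $(i_0,j_0)$ coordinate is bounded away from $0$ and $\infty$, and the others tend to $0$. A subsequence thus converges to $u_{i_0j_0}(c) \in \Sigma$ with $0 \neq c \in V'_{i_0j_0}$. This contradiction proves the claim.

When $s'=0$, the product lies in $\Sigma$ exactly when $a \in A_0$. We thus obtain the stated bijection, and it is an isometry. On both sides the balls of a given radius are the cosets of a subgroup, so it preserves Haar measure.
\end{proof}

\begin{lemma} \label{L:equivalence}
The relation ``$i=j$ or $V_{ij} \neq 0$'' is an equivalence relation on $\{1,\dots,n\}$.
\end{lemma}
\begin{proof}
For distinct $i,j,j'$, taking commutators gives
\begin{equation} \label{eq:commutator}
V_{ij}V_{jj'} \subseteq V_{ij'},
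\end{equation}
so the relation is transitive. By Lemma~\ref{L:local product}, conjugation by $b \in A_0$ scales Haar measure on $\Sigma$ by $\prod_{i \neq j} |b_i/b_j|^{\delta_{ij}}$. This factor is $1$ because $\Sigma$ is unimodular. Letting $b$ vary, we obtain
\begin{equation} \label{eq:balance}
\sum_{j \neq i} \delta_{ij} = \sum_{j \neq i} \delta_{ji} \qquad (i=1,\dots,n).
\end{equation}
Fix $j_0$, and let $I$ consist of $j_0$ and all $j$ with $V_{j_0j} \neq 0$. By transitivity, $\delta_{ij} = 0$ for $i \in I$ and $j \notin I$. Summing \eqref{eq:balance} over $i \in I$ shows that $\delta_{ji} = 0$ for these pairs as well. Hence $V_{jj_0} \neq 0$ implies $j \in I$, which is symmetry.
\end{proof}

Let $I_1,\dots,I_e$ be the equivalence classes.

\begin{prop} \label{P:structure}
After conjugating $\Sigma$ by a diagonal element of $\GL_n(k)$, the following statements hold.
\begin{enumerate}
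\item[(a)]
For each class $I_\beta$ with at least two elements, there is a closed subfield $l_\beta \subseteq k$ of finite index such that $V_{ij} = l_{ij} = l_\beta$ for all distinct $i,j \in I_\beta$.
\item[(b)]
The group $H = \prod_\beta \SL_{I_\beta}(l_\beta)$, in which singleton classes contribute trivial factors, is normalized by $A_0$, and $HA_0$ is an open subgroup of $\Sigma$.
\end{enumerate}
\end{prop}
\begin{proof}
We first show that
\begin{equation} \label{eq:quadratic}
s^2 s' \in V_{ij} \qquad (s \in V_{ij},\ s' \in V_{ji}).
\end{equation}
For $b \in A_0$ and $c = b_j/b_i$, the element $b\, u_{ij}(s) u_{ji}(cs') u_{ij}(-s)\, b^{-1}$ lies in $\Sigma$. It agrees with the identity outside the rows and columns $i,j$, where it equals
\[
\begin{pmatrix} 1+css' & -s^2s' \\ c^2s' & 1-css' \end{pmatrix}.
\]
Letting $c$ tend to $0$ gives \eqref{eq:quadratic}.

Now choose an index $i$ in each class, and conjugate so that $1 \in V_{ij}$ for every other $j$ in that class. By \eqref{eq:quadratic}, we have $V_{ji} \subseteq V_{ij}$, and also $(s')^2 V_{ij} \subseteq V_{ji}$ for any nonzero $s' \in V_{ji}$. Both groups are finite-dimensional vector spaces over the closed field generated by the ratios $b_i/b_j$ with $b \in A_0$. Hence $V_{ij} = V_{ji}$.

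Write $V = V_{ij}$ and $l = l_{ij}$. Then $l \subseteq V$, and \eqref{eq:quadratic} says that $s^2 \in l$ for all $s \in V$. If $p$ is odd, then $2s = (1+s)^2 - 1 - s^2 \in l$, so $V = l$. If $p=2$, then $l \subseteq V \subseteq l^{1/2}$ and $[l^{1/2}:l] = 2$. In this case $V$ is one of the two fields $l$ and $l^{1/2}$, and so again $V = l$ by the definition of $l_{ij}$.

This proves (a) for classes of size $2$. In a larger class, \eqref{eq:commutator} shows first that all of the groups $V_{jj'}$ contain $1$, and then that they are all equal. So (a) holds in general.

The elementary matrices generate $\SL_{I_\beta}(l_\beta)$, so $H \subseteq \Sigma$. The group $A_0$ normalizes $H$ because $b_i/b_j \in l_\beta$ for $b \in A_0$ and $i,j \in I_\beta$. Finally, $HA_0$ is open by Lemma~\ref{L:local product}.
\end{proof}

\section{Recovering the division algebra}
\label{sec:recover}

We now pass from the local fields $l_\beta$ to a global field.

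\begin{theorem} \label{T:recover}
Let $\Sigma$ be a closed subgroup of $G$ such that $A_0 = A \cap \Sigma$ is cocompact in $A$, and let $\Lambda = g\calO^n$ be a lattice. Assume that:
\begin{enumerate}
\item[(i)]
the stabilizer of $\Lambda$ in $\Sigma$ is cocompact;
\item[(ii)]
for every $\sigma \in \Sigma$, no nonzero vector of $\sigma\Lambda$ has a vanishing coordinate;
\item[(iii)]
some $\delta_{ij}$ is nonzero.
\end{enumerate}
Then $g$ is of division type, for a datum satisfying $\sum_{j \neq i} \delta_{ij} = (d-1)/m$ for all $i$.
\end{theorem}

The proof occupies this section. The stabilizer in (i) is discrete, so $\Sigma$ is unimodular and \S\ref{sec:subgroups} applies. Replacing $(\Sigma,\Lambda)$ with $(\tau\Sigma\tau^{-1},\tau\Lambda)$ for a diagonal $\tau$, we may assume the conclusions of Proposition~\ref{P:structure}; we will show that $\Lambda$ is then standard. We may also replace $\Sigma$ with $HA_0$. This preserves (i), since the orbits of an open subgroup on a compact homogeneous space are compact.

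Let $\Delta$ be the stabilizer of $\Lambda$ in $\Sigma = HA_0$, and put $W = K\Lambda$. For a block diagonal matrix $\gamma$, write $\gamma_\beta$ for its block on $I_\beta$. Our supply of elements of $\Delta$ comes from Selberg's recurrence property, as in the Borel density theorem \cite{Bor60}.

\begin{lemma} \label{L:recurrence}
Let $\Delta'$ be a cocompact discrete subgroup of a closed subgroup $S$ of $G$. For every $\sigma \in S$ and every compact open subgroup $\Omega$ of $S$, the set $\Omega\sigma^N\Omega$ meets $\Delta'$ for infinitely many $N>0$.
\end{lemma}
\begin{proof}
The space $S/\Delta'$ has an invariant probability measure. Apply Poincar\'e recurrence to $\sigma$ and the open set $\Omega\Delta'/\Delta'$.
\end{proof}

We will use this to approximate the projections $hE_{ii}h^{-1}$ with $h \in H$. Note that
\[
u_{ij}(s)E_{ii}u_{ij}(-s) = E_{ii} - sE_{ij}.
\]
Consequently, if $I_\beta$ is not a singleton, then the projections with $i \in I_\beta$ generate the ring $M_{I_\beta}(l_\beta)$.

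\begin{lemma} \label{L:center}
The center of the $K$-span of $\Delta$ in $\End_K(W)$ is a field $K'$ of degree $e$ over $K$. The place $\infty$ splits completely in $K'$, into places $w_\beta$ such that $W \otimes_{K'} K'_{w_\beta} = k^{I_\beta}$. In particular, all classes have the same size $d = \dim_{K'} W \geq 2$.
\end{lemma}
\begin{proof}
Fix $i$ and $h \in H$, and put $P = hE_{ii}h^{-1}$. Choose $b \in A_0$ with $|b_i| > |b_j|$ for all $j \neq i$, and put $\sigma = hbh^{-1}$. Then $b_i^{-N}\sigma^N \to P$. The $k$-span of $\Delta$ is closed, so by Lemma~\ref{L:recurrence} it meets $\Omega P \Omega$ for every compact open subgroup $\Omega$ of $\Sigma$. It therefore contains $P$. It follows that the $k$-span of $\Delta$ is $\prod_\beta M_{I_\beta}(k)$.

Taking centers, we see that $K' \otimes_K k = k^e$, acting by scalars on the blocks. If $K'$ were not a field, it would contain an idempotent $\varepsilon \neq 0,1$. This would be a coordinate projection, and a nonzero vector of $\varepsilon W \cap \Lambda$ would contradict (ii). The remaining assertions follow, with $d \geq 2$ by (iii).
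\end{proof}

Each $\gamma \in \Delta$ is $K'$-linear. From now on $\tr \gamma$ and $\det \gamma$ denote its trace and determinant over $K'$; their images at $w_\beta$ are the trace and determinant of $\gamma_\beta$. Since $\gamma$ preserves $\Lambda$, they lie in the integral closure $\calO'$ of $\calO$ in $K'$.

\begin{lemma} \label{L:cocompact}
The group $\Delta_0 = \Delta \cap H$ is cocompact in $H$.
\end{lemma}
\begin{proof}
Let $\Sigma_1$ be the kernel of the homomorphism $\Sigma \to (k^\times)^e$ given by the determinants of the blocks. The image of $\Delta$ is contained in $\calO'$, so it is discrete. Hence $\Sigma_1\Delta$ is closed in $\Sigma$, and $\Delta_1 = \Delta \cap \Sigma_1$ is cocompact in $\Sigma_1$.

We have $\Sigma_1 = HA_1$, where $A_1 = A_0 \cap \Sigma_1$. The abelian group $\Sigma_1/H$ is compact, because $A \cap H$ is cocompact in the group of all diagonal matrices whose blocks have determinant $1$. As $H$ is compactly generated, so is $\Sigma_1$, and thus $\Delta_1$ is finitely generated.

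For $b \in A_1$, the block $b_\beta$ is the product of a scalar $c \in k^\times$ and a diagonal matrix over $l_\beta$. Taking determinants gives $c^d \in l_\beta$, so $b^d \in H$. The image of $\Delta_1$ in $\Sigma_1/H$ is therefore a finitely generated abelian group killed by $d$, hence finite. So $\Delta_0$ has finite index in $\Delta_1$. It is thus cocompact in $\Sigma_1$, and in the closed subgroup $H$.
\end{proof}

We finish with a trace field argument in the manner of Vinberg \cite{Vin71}.

\begin{proof}[Proof of Theorem~\ref{T:recover}]
Let $F$ be the subfield of $K'$ generated by the traces of the elements of $\Delta_0$. Let $D$ be the $F$-span of $\Delta_0$ in $\End_{K'}(W)$.

Fix $\beta$, an index $i \in I_\beta$, and $h \in \SL_{I_\beta}(l_\beta)$, and put $P = hE_{ii}h^{-1}$. Choose a diagonal $b \in \SL_{I_\beta}(l_\beta)$ whose $i$-th entry is larger in absolute value than the others. Apply Lemma~\ref{L:recurrence} to $\Delta_0 \subset H$, with $\sigma = hbh^{-1}$ and $\Omega = H \cap G_r$. Taking $r$ and $N$ large, we obtain elements $\gamma \in \Delta_0$ for which $b_i^{-N}\gamma_\beta$ is arbitrarily close to $P$, while the other blocks have entries in $\frako$. Since $P$ has trace $1$ and $|b_i|>1$, these elements have two properties:
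\begin{itemize}
\item
$\tr \gamma$ has a pole at $w_\beta$, and at no other place of $K'$;
\item
the block on $I_\beta$ of $\gamma/\tr\gamma \in D$ is arbitrarily close to $P$.
\end{itemize}

By the first property, $F$ contains a nonconstant element, so it has finite index $m$ in $K'$. By the same property, $w_\beta$ is the only place of $K'$ above its restriction $v_\beta$ to $F$. The closure $F_\beta$ of $F$ at $w_\beta$ thus has index $m$ in $k$. It is contained in $l_\beta$.

By the second property, the blocks $\gamma_\beta$ for $\gamma \in \Delta_0$ span $M_{I_\beta}(k)$ over $k$. Hence $\Delta_0$ contains a $K'$-basis $\eta_1,\dots,\eta_{d^2}$ of $\End_{K'}(W)$. The trace pairing is nondegenerate, so the coordinates of any $\gamma \in \Delta_0$ in this basis solve a nonsingular linear system with coefficients $\tr(\eta_j\eta_{j'}) \in F$ and right-hand sides $\tr(\gamma\eta_{j'}) \in F$. They therefore lie in $F$. Thus $D \otimes_F K' = \End_{K'}(W)$, and $D$ is central simple of degree $d$ over $F$.

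The homomorphism $D \otimes_F F_\beta \to M_{I_\beta}(l_\beta)$ has closed image, which contains all of the projections $P$. It is therefore onto. Comparing dimensions over $F_\beta$, we find that $F_\beta = l_\beta$ and that the homomorphism is an isomorphism.

Suppose that $D$ is not a division algebra, and choose an idempotent $\varepsilon \neq 0,1$ in $D$. Its block $\varepsilon_1 \in M_{I_1}(l_1)$ is singular, so there is $\sigma \in \SL_{I_1}(l_1)$ such that $\sigma\varepsilon_1$ has a zero row. For nonzero $x \in \varepsilon W \cap \Lambda$, the vector $\sigma x$ then has a vanishing coordinate, contrary to (ii).

We conclude that $(K',F,D)$ is a division datum for which $\Lambda$ is standard. Moreover, $\delta_{ij}$ is $1/m$ if $i$ and $j$ are in the same class, and $0$ otherwise.
\end{proof}

\section{Entropy and dimension}

We can now prove the main results. The deep input is \cite[Theorem~1.1]{ELM20}, which for our $\Gamma$ and $n \geq 3$ reads as follows.

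\begin{theorem}[Einsiedler--Lindenstrauss--Mohammadi] \label{T:ELM}
Let $\mu$ be an $A$-invariant ergodic probability measure on $X$ with $h_\mu(a) > 0$ for some $a \in A$. Then there exist a closed subgroup $\Sigma$ of $G$ such that $A/(A \cap \Sigma)$ is compact, and a $\Sigma$-invariant probability measure $\nu$ on a closed orbit $\Sigma x$, such that
\[
\mu = \int_{A/(A \cap \Sigma)} a_*\nu \, da.
\]
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{T:measures}]
In the notation of Theorem~\ref{T:ELM}, the support of $\mu$ is $A\Sigma x$. Thus $\Sigma x$ is compact, and each of its points has bounded $A$-orbit. Using Lemma~\ref{L:mahler}, we see that conditions (i) and (ii) of Theorem~\ref{T:recover} hold at every point of $\Sigma x$.

If (iii) failed, then $A \cap \Sigma$ would be open in $\Sigma$ by Lemma~\ref{L:local product}. The support of $\mu$ would then be a finite union of compact $A$-orbits. On these every element of $A$ acts as a translation of a compact group, with entropy zero. So (iii) holds too, and Theorem~\ref{T:recover} applies. As the class of matrices of division type is stable under $A$, this proves the theorem.
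\end{proof}

To pass from measures to dimension, we follow the strategy of \cite{EKL06}. Since we need an exact bound, we treat one linear form at a time, using a diagonal element which expands all perturbations of that form at the same rate. For the standard facts about entropy, see \cite{Wal82}.

\begin{defn} \label{D:partition}
Fix an index $i$, and let $a \in A$ have $i$-th entry $\varpi^{1-n}$ and all other entries $\varpi$. For $T \geq 0$, put
\[
G_r(T) = \bigcap_{N=0}^T a^{-N}G_r a^N = \{\sigma \in G_r : \sigma_{ij} \in \varpi^{r+nT}\frako \text{ for all } j \neq i\}.
\]
This subgroup has index $Q^{n(n-1)T}$ in $G_r$. Hence for $r' \geq r$,
\begin{equation} \label{eq:index}
[G_r(T):G_{r'}(T)] = [G_r:G_{r'}].
\end{equation}
Let $Y \subset X$ be nonempty, compact and $A$-invariant. Take $r>n$ so large that $G_{r-n}$ meets the stabilizer of each point of $Y$ trivially. Let $\calP_r$ be the partition of $Y$ by $G_r$-orbits; it consists of finitely many open and closed sets. Put $\calP_r(T) = \bigvee_{N=0}^T a^{-N}\calP_r$.
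\end{defn}

\begin{lemma} \label{L:atoms}
In the situation of Definition~\ref{D:partition}, the following statements hold.
\begin{enumerate}
\item[(a)]
Let $y \in Y$ and $\sigma \in G_r$ satisfy $\sigma y \in Y$. Then $y$ and $\sigma y$ lie in the same atom of $\calP_r(T)$ if and only if $\sigma \in G_r(T)$.
\item[(b)]
Every $a$-invariant probability measure $\mu$ on $Y$ satisfies $h_\mu(a) = h_\mu(a,\calP_r)$.
\item[(c)]
There is an $A$-invariant, $A$-ergodic probability measure $\mu$ on $Y$ for which $h_\mu(a)$ equals the topological entropy of $a$ on $Y$.
\end{enumerate}
\end{lemma}
\begin{proof}
In (a), sufficiency is clear. For necessity, suppose inductively that $a^N\sigma a^{-N} \in G_r$ for some $N<T$. Then $a^{N+1}\sigma a^{-N-1}$ lies in $G_{r-n}$, and it has the same effect on $a^{N+1}y$ as some element of $G_r$. By the choice of $r$, it is equal to that element.

By (a) and \eqref{eq:index}, each atom of $\calP_r(T)$ contains at most $[G_r:G_{r'}]$ atoms of $\calP_{r'}(T)$. So $h_\mu(a,\calP_{r'}) = h_\mu(a,\calP_r)$ for all $r' \geq r$, and letting $r' \to \infty$ gives (b).

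By (b), the affine function $\mu \mapsto h_\mu(a)$ is upper semicontinuous. By the variational principle, the $a$-invariant measures whose entropy is the topological entropy therefore form a nonempty compact convex set. The abelian group $A$ preserves this set, so it has a fixed point there by the Markov--Kakutani theorem. The fixed points form a closed face of the set of all $A$-invariant probability measures on $Y$. Any extreme point of this face is $A$-ergodic, which proves (c).
\end{proof}

\begin{prop} \label{P:entropy}
The topological entropy of $a$ on $Y$ is at most $n\rho_n\log Q$.
\end{prop}
\begin{proof}
Take $\mu$ as in Lemma~\ref{L:atoms}(c). We may assume that $h_\mu(a)>0$. As in the proof of Theorem~\ref{T:measures}, we have $\supp \mu = A\Sigma x$ with $\Sigma x$ compact, and Theorem~\ref{T:recover} gives
\[
\delta := \sum_{j \neq i} \delta_{ij} \leq \rho_n.
\]

Write $A = C\,(A \cap \Sigma)$ with $C \subset A$ compact. Choose $r'$ so large that Lemma~\ref{L:local product} holds for $r'$ and that $cG_{r'}c^{-1} \subseteq G_r$ for all $c \in C$. By compactness, $\supp \mu$ is covered by finitely many sets of the form
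\[
(A \cap G_r)\, c\, (\Sigma \cap G_{r'})\, z \qquad (c \in C,\ z \in \Sigma x).
\]
Both $A \cap G_r$ and $cG_{r'}(T)c^{-1}$ are contained in $G_r(T)$. Hence such a set meets at most $[\Sigma \cap G_{r'} : \Sigma \cap G_{r'}(T)]$ atoms of $\calP_r(T)$.

In the coordinates of Lemma~\ref{L:local product}, the subgroup $\Sigma \cap G_{r'}(T)$ contains every element with $s_{ij} \in \varpi^{r'+nT}\frako$ for all $j \neq i$. Its Haar measure is thus at least a positive constant times $Q^{-nT\delta}$, and its index is $O(Q^{nT\delta})$. By Lemma~\ref{L:atoms}(b), we get $h_\mu(a) \leq n\delta\log Q$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:main}]
By Lemma~\ref{L:mahler}, $\calB_n$ is a countable union of sets
\[
B = \{g \in G_r g_0 : g\Gamma \in Y\},
\]
with $g_0 \in G$, and with $Y$ and $r$ as in Definition~\ref{D:partition}. In view of Corollary~\ref{C:lower bound}, it suffices to show that each $B$ has upper box dimension at most $n-1+n\rho_n$.

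For $g \in B$, write $h = gg_0^{-1} \in G_r$ and put $x_i(g) = (h_{ij}/h_{ii})_{j \neq i}$. Fix $i$, and suppose that $g,g' \in B$ map to the same atom of the corresponding partition $\calP_r(T)$. By Lemma~\ref{L:atoms}(a), we have $g'g^{-1} \in G_r(T)$. The $i$-th rows of $gg_0^{-1}$ and $g'g_0^{-1}$ are then proportional modulo $\varpi^{nT}$, so $x_i(g) \equiv x_i(g') \pmod{\varpi^{nT}}$. By Proposition~\ref{P:entropy}, it follows that $x_i$ takes at most $Q^{nT(\rho_n+o(1))}$ values modulo $\varpi^{nT}$ on $B$, as $T \to \infty$.

Since $\det h = 1$, the residue of $h$ modulo $\varpi^{nT}$ is determined by those of $x_1,\dots,x_n$ and $h_{22},\dots,h_{nn}$. Hence $Bg_0^{-1}$ is covered by $Q^{nT(n-1+n\rho_n+o(1))}$ balls of radius $Q^{-nT}$, as required.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{C:not closed}]
If $Ag\Gamma$ is compact, then there is $\gamma \in \Gamma$ such that $g\gamma g^{-1}$ is diagonal with distinct entries. For a given $\gamma$, such $g$ form finitely many cosets of $A$. So the $g$ with compact orbit form a set of Hausdorff dimension at most $n-1$, which cannot be all of $\calB_n$.
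\end{proof}

Our results do not classify the individual bounded orbits. The following question remains open.

\begin{problem}
Does the set of elements of $\calB_3$ which are not of division type have Hausdorff dimension $2$?
\end{problem}

\section{Examples}
\label{sec:examples}

It remains to compute $\rho_n$ in the cases mentioned in the introduction. Recall that $\rho_n \leq (n-1)/n$; equality holds exactly when there is a datum with $d = m = n$.

\begin{proof}[Proof of Theorem~\ref{T:polynomial}]
Lemma~\ref{L:data exist} with $\phi = t$ gives a datum with $d=m=n$. Now apply Theorem~\ref{T:main}.
\end{proof}

When $\FF_q$ contains enough roots of unity, a family of forms of this dimension is easy to write down.

\begin{example}
Let $\calO = \FF_q[t]$ with $n \mid q-1$. Let $\theta$ generate $\FF_q^\times$, and let $\zeta \in \FF_q^\times$ have order $n$. Put $F = \FF_q(t^n)$ and $l = \FF_q((t^{-n}))$, and let $\eta \in l$ be an $n$-th root of $1-\theta t^{-n}$. We claim that for every basis $\xi_1,\dots,\xi_n$ of $k$ over $l$, the form
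\[
\prod_{i=1}^n \Bigl( \sum_{j=0}^{n-1} \eta^j\, \xi_i(\zeta^j t)\, v_j \Bigr)
\]
is bounded away from zero on $\FF_q[t]^n \setminus \{0\}$.

To see this, let $\sigma$ be the automorphism $t \mapsto \zeta^{-1}t$ of $k$. Let $D \subset \End_l(k)$ consist of the operators $v = \sum_{j=0}^{n-1} (\eta\sigma)^j v_j$ with $v_j \in K$. This is a cyclic algebra of degree $n$ over $F$, with $(\eta\sigma)^n = 1-\theta t^{-n}$ and $D \otimes_F l = \End_l(k)$. It is a division algebra, since $1-\theta t^{-n}$ has a simple zero at a place of $F$ which is inert in $K$.

Let $D$ act by left multiplication on the right $K$-vector space $W = D$. The $i$-th factor of our form is $v^*(\xi_i)$, where $v^*$ is the adjoint of $v$ for the trace pairing of $k/l$. In these coordinates, left multiplication by $\End_l(k)$ is given by $M_n(l)$. The resulting lattice is thus standard, and Proposition~\ref{P:positive minimum} proves the claim.
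\end{example}

Purely inseparable subfields give the maximal value for every $K$.

\begin{theorem}
If $n$ is a power of $p$, then $\calB_n$ has dimension $2(n-1)$ for all $K$ and $\infty$.
\end{theorem}
\begin{proof}
Let $F$ be the subfield of $n$-th powers in $K$. Then $K/F$ is purely inseparable of degree $n$, so it has local degree $n$ at every place. A division algebra over $F$ with invariants $1/n$ and $-1/n$ at two places not below $\infty$, and $0$ elsewhere, gives a datum with $d=m=n$.
\end{proof}

In the other direction, changing the place $\infty$ can bring the dimension as close as we like to the real value.

\begin{theorem}
Let $K = \FF_p(t)$, and let $\infty$ be a place of prime degree $f \geq 3$. If $n \geq 3$ is a prime different from $p$ and $f$, then $\calB_n$ has dimension $(n-1)(1+1/f)$.
\end{theorem}
\begin{proof}
Since $n$ is prime, every datum has $K' = K$ and $d=n$. Lemma~\ref{L:data exist}, applied to a function $\phi$ with a simple pole at $\infty$, gives one with $m = nf$. It thus suffices to show that $f$ divides $m$ for every datum.

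Let $F_s$ be the separable closure of $F$ in $K$, and put $m_s = [F_s:F]$. We have $m_s>1$, because $n$ divides $m$ and $n \neq p$. Both $F$ and $F_s$ have genus $0$, and the place of $F_s$ below $\infty$ has degree $f$. Its residue degree over $F$ is $1$ or $f$. In the first case it would be totally ramified over $F$, and the Riemann--Hurwitz formula would give $f(m_s-1) \leq 2m_s-2$, which is false. So the residue degree is $f$. Since there is only one place above $v_1$, it follows that $f$ divides $m$.
\end{proof}

\end{document}
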